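# Higher rank lattices acting on arbitrary metric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Haettel proved that every action of a higher rank lattice on a Gromov hyperbolic space is elliptic or parabolic. We prove a dichotomy for actions on arbitrary metric spaces: either orbits grow sublinearly, or the asymptotic cones of the space contain isometric copies of all countable subsets of a Finsler Euclidean building. Orbits are therefore sublinear in spaces of asymptotic rank below that of the simple factors, in coarse median spaces of any finite rank, and in spaces quasi-isometric to subsets of $L^1$. The main step shows that every lattice element is a product of a bounded number of typical elements.

## 1. Introduction

Throughout, $G=G_1\times\dots\times G_s$, where $G_i$ is the group of points of a connected almost simple algebraic group of rank $r_i\ge1$ over a local field of any characteristic. We let $\Gamma<G$ be a lattice, not necessarily uniform.

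### Known results

Haettel [H] proved that if all $r_i\geq 2$, every isometric action of $\Gamma$ on a hyperbolic space is elliptic or parabolic. Bader, Caprace, Furman and Sisto [BCFS] allowed rank one factors when $G$ is a real Lie group. They showed that coarsely minimal hyperbolic actions of irreducible higher rank lattices come from those factors, and they left open the extension to other local fields. Both theorems require a hyperbolic target.

In a different direction, Bader, Bader, Bader and Sauer [BBBS] recently proved Farb's conjecture. They show, in particular, that a lattice in a simple real or $p$-adic group of rank $r\ge2$ has a finite orbit on every contractible simplicial complex of dimension less than $r$.

### New results

An isometric action on a pointed metric space $(X,o)$ is *sublinear* if $d(o,\gamma o)/|\gamma|_\Gamma\to0$ as the word length $|\gamma|_\Gamma$ tends to infinity. An *asymptotic cone* is an ultralimit $X_\omega=\lim_\omega(X,d/\lambda_n,o)$ with $\lambda_n\to\infty$.

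**Theorem A.** *Suppose $r=\min_i r_i\ge2$, and let $\Gamma$ act isometrically on any metric space $X$. If the action is not sublinear, then every asymptotic cone of $X$ contains*

1. *an isometric copy of an $r$-dimensional normed space, and*
2. *finite subsets whose least bi-Lipschitz distortion in $L^1$ is arbitrarily large.*

Thus the action is sublinear in each of the following cases.

- $X$ has asymptotic rank less than $r$. Hyperbolic spaces have asymptotic rank at most one, and a sublinear action has no loxodromic element. So Haettel's theorem is a special case.
- $X$ is quasi-isometric to a subset of $L^1$.
- $X$ is a geodesic coarse median space of any finite rank. Its cones are bi-Lipschitz to median metric spaces [Bow, Theorem 6.9], and these embed isometrically in $L^1$ [CDH]. The action need not respect the coarse median.

The dimension in (1) is sharp, by the action on the symmetric space or building of a factor of rank $r$. Sublinearity cannot be replaced by a bound $O(|\gamma|_\Gamma^\beta)$ with fixed $\beta<1$: for every $\alpha<1$, the cones of $(\Gamma,d_\Gamma^\alpha)$ contain no nontrivial geodesic.

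Call $(G,\Gamma)$ *admissible* if the algebraic groups are simply connected, $\sum r_i\ge2$, and no $G_i$ has almost invariant vectors in $L^2_0(\Gamma\backslash G)$. For irreducible lattices, the last condition holds if all $r_i\ge2$ (property (T)), if $G$ is real (see [KS]), and for congruence lattices over number fields [Cl].

Let $|g|$ be the word length on $G$ for a compact generating set. Let $\mu$ be the invariant probability measure on $\Omega=\Gamma\backslash G$, and let $c:\Omega\times G\to\Gamma$ be the return cocycle. These choices are fixed in §2. For an integer $R\geq 1$, call a symmetric set $S\subset\Gamma$ containing $e$ *$(R,\varepsilon)$-typical* if
$$\mu\{x: c(x,g)\notin S\}\le\varepsilon\qquad\text{whenever }|g|\le R.$$
Given an action on $(X,o)$, put
$$\ell(\gamma)=d(o,\gamma o),\qquad L(g)=\int_\Omega \ell(c(x,g))\,d\mu(x).$$

**Theorem B.** *Let $(G,\Gamma)$ be admissible. There are $m\in\mathbb N$ and $\varepsilon>0$ such that, for all $R$, every $(R,\varepsilon)$-typical set $S$ satisfies $S^m\supset\{\gamma\in\Gamma:|\gamma|\le R\}$. Consequently, for every isometric action,*
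$$\max_{|\gamma|\le R}\ell(\gamma)\le\frac m\varepsilon\sup_{|g|\le R}L(g).$$

Let $\kappa:G\to\mathfrak a=\bigoplus\mathfrak a_i$ be the Cartan projection and $W$ the Weyl group. Let $\operatorname{Cone}(G)$ be the group of sequences $(g_n)$ with $|g_n|=O(\lambda_n)$, with the pseudometric $d_\omega(g,h)=\lim_\omega|g_n^{-1}h_n|/\lambda_n$.

**Theorem C.** *Let $(G,\Gamma)$ be admissible. For every isometric action on a metric space $X$ there is a $W$-invariant seminorm $N$ on $\mathfrak a$ with the following properties.*

(a) *$\int_\Omega|\ell(c(x,g))-N(\kappa(g))|\,d\mu(x)=o(|g|)$ as $|g|\to\infty$.*

(b) *The action is sublinear if and only if $N=0$.*

(c) *Put $d_N(g,h)=\lim_\omega N(\kappa(g_n^{-1}h_n))/\lambda_n$. Every countable subset of $(\operatorname{Cone}(G),d_N)$ admits a distance-preserving map to $X_\omega$.*

We give two further applications.

**Corollary D.** *If $r=\min_i r_i\ge2$, every isometric action of $\Gamma$ on a complete CAT(0) space of geometric dimension less than $r$ has a fixed point.*

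For simple $G$, this extends the CAT(0) case of [BBBS] from complexes to arbitrary complete spaces, and to positive characteristic.

**Theorem E.** *Let $(G,\Gamma)$ be admissible, and let $\Gamma$ act isometrically on a hyperbolic space. Either the action is elliptic or parabolic, or there are a rank one factor $G_i$ and a constant $C$ such that*
$$C^{-1}|\gamma_i|-C\le d(o,\gamma o)\le C|\gamma_i|+C\qquad\text{for all }\gamma=(\gamma_1,\dots,\gamma_s)\in\Gamma.$$

In the second case the orbit is equivariantly quasi-isometric to the symmetric space or tree of $G_i$. This extends the classification of [BCFS] to all local fields, under the spectral gap hypothesis.

### Earlier ideas used here

The function $L$ is the displacement function of the induced action in [H]. Theorem C(b) is an analogue, for arbitrary length functions, of a theorem of Brown, Fisher and Hurtado on derivative cocycles [BFH]. Our proof is different: it makes a detour in a random flat, and uses exponential mixing and Margulis's thickening argument. Section 5 combines Haettel's idea of following a wall through branching flats with the monotone cuts of Cheeger and Kleiner [CK]. Corollary D uses Izeki's theorem [I] and ultralimit arguments as in [HIJKW]. The use of bounded Radon–Nikodym derivatives in §7 comes from [BCFS].

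## 2. Preliminaries

The letter $C$ denotes positive constants that may change from line to line. In §§2–3 they depend only on $G$, $\Gamma$ and the choices below. We assume $(G,\Gamma)$ is admissible except in §6.

**Structure theory** (see [Bo, §21] and [M, Chapter I]). In each factor choose a maximal split torus with cocharacter lattice $\Lambda_i$, and a scalar $t_i$ of absolute value greater than one. Put $\Lambda=\bigoplus\Lambda_i$, and give $\mathfrak a=\Lambda\otimes\mathbb R$ a $W$-invariant Euclidean norm. For $v\in\Lambda$ write $a^v=(v_i(t_i))_i$. Let $\Lambda^+$ be the set of dominant elements. Let $P^\pm$ be the corresponding opposite minimal parabolic subgroups, with unipotent radicals $U^\pm$.

Let $K=\prod K_i$ be a good maximal compact subgroup. Choose a compact symmetric generating neighbourhood $B=\prod B_i$ of $e$ such that $KBK=B$ and $G=\bigcup_{v\in\Lambda^+}Ba^vB$. Let $|g|$ be the word length for $B$, and put $d_G(g,h)=|g^{-1}h|$. Choose $\kappa(g)\in\Lambda^+$, factor by factor, so that $g\in Ba^{\kappa(g)}B$ and $\kappa(e)=0$. We use the following standard facts.

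- $C^{-1}\|v\|\le|a^v|\le C\|v\|$.
- The product maps $U^+\times P^-\to G$ and $U^-\times P^+\to G$ are homeomorphisms onto open sets.
- If $p^\pm$ range over bounded subsets of $P^\pm$ and $v$ ranges over $\Lambda^+$, then
$$a^{-v}p^+a^v\quad\text{and}\quad a^vp^-a^{-v}\quad\text{remain bounded.}\tag{1}$$

**Exponential mixing.** Let $\pi$ be the representation of $G$ on $L^2_0(\Omega)$. There is $c_0>0$ such that all $K$-finite vectors $\xi,\eta$ satisfy
$$|\langle\pi(g)\xi,\eta\rangle|\le Ce^{-c_0|g|}\big(\dim\langle K\xi\rangle\,\dim\langle K\eta\rangle\big)^C\|\xi\|\|\eta\|.\tag{2}$$
For one simple factor this is the standard decay estimate for representations with spectral gap; see [CHH] and [GN, Chapter 5]. For a product, apply it in the factor where $|g_i|$ is largest, absorbing the other components of $g$ into $\xi$.

**The cocycle.** For $x=\Gamma h$ put $\operatorname{ht}(x)=\min_{\gamma\in\Gamma}|\gamma h|$. Choose a Borel fundamental domain $F$ with $|f|=\operatorname{ht}(\Gamma f)$ for all $f\in F$. Then $e\in F$. Write each $h\in G$ as $[h]f$ with $[h]\in\Gamma$ and $f\in F$, and set
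$$c(\Gamma h,g)=[h]^{-1}[hg].$$
Then $c(x,gg')=c(x,g)c(xg,g')$. If $f,f'\in F$ represent $x$ and $xg$, then $c(x,g)=fgf'^{-1}$. Hence
$$|c(x,g)|\le2\operatorname{ht}(x)+2|g|.\tag{3}$$

The function $\operatorname{ht}$ is integrable. Indeed, the sets $\{\operatorname{ht}\le1\}$ and $\{\operatorname{ht}>n+1\}$ are $K$-invariant, and the translate of the first by an element of length $n$ misses the second. Applying (2) to their centred indicator functions gives $\mu\{\operatorname{ht}>n+1\}\le Ce^{-c_0n}$.

## 3. Factorization into typical elements

By the cocycle identity, an $(R,\varepsilon)$-typical set $S$ satisfies
$$\mu\{x:c(x,g)\notin S^j\}\le j\varepsilon\qquad\text{for }|g|\le jR.\tag{4}$$

**Lemma 3.1.** *For each finite $\Sigma\subset\Gamma$ there are $j$ and $\varepsilon>0$ such that $\Sigma\subset S^j$ for every $(1,\varepsilon)$-typical set $S$.*

*Proof.* For $\sigma\in\Sigma$, Fubini's theorem gives $\int_G\mu\{x:c(x,g)=\sigma\}\,dg=\operatorname{vol}(F)>0$. Choose $g_\sigma$ with $p_\sigma=\mu\{x:c(x,g_\sigma)=\sigma\}>0$. Take $j>\max|g_\sigma|$ and $\varepsilon<\min p_\sigma/j$, and apply (4). ∎

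**Lemma 3.2.** *For each $n\ge1$ there is a probability measure $\varphi_n$ on $G$ such that:*

(a) *$g^{-1}zg\in B$ whenever $z\in\operatorname{supp}\varphi_n$ and $|g|\le n$;*

(b) *if $q\in B$, $g\in G$, and $z,z'$ are independent with law $\varphi_n$, then $\Gamma qzgz'$ has a density $f$ with respect to $\mu$, and $\|f\|_2\le1+Ce^{Cn-c_0|g|}$.*

*Proof.* Fix faithful linear representations of the factors, so that $\|g_i^{\pm1}\|\le e^{C|g|}$. Put $\delta=e^{-C_0n}$ and $V=\{z:\|z_i-1\|\le\delta\text{ for all }i\}$. For a sufficiently large fixed $C_0$, we have $g^{-1}V^3g\subset B$ whenever $|g|\le n$. The factors are analytic manifolds, so $\operatorname{vol}(V)\ge C^{-1}\delta^C$. Let $\beta$ be normalized Haar measure on $V$.

Write $K=K_\infty\times K_f$ for the Archimedean and non-Archimedean parts. Then $K'=K_f\cap V$ is a subgroup of index at most $C\delta^{-C}$ in $K_f$. Choose a smooth symmetric probability density $\psi_\infty$ on $K_\infty$, supported in $V$, each of whose $C^l$ norms is polynomially bounded in $\delta^{-1}$. Let $\psi$ be its product with the Haar probability measure of $K'$. Set $\varphi_n=\psi*\beta*\psi$. This satisfies (a).

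For $\xi\in L^2_0(\Omega)$, decompose $\pi(\psi)\xi=\sum_\tau\xi_\tau$ into $K_\infty$-isotypic components. Then
$$\|\xi_\tau\|\le\|\tau(\psi_\infty)\|\,\|\xi\|,\qquad \dim\langle K\xi_\tau\rangle\le(\dim\tau)^2[K_f:K'].$$
For each fixed exponent $b$, the sum $\sum_\tau(\dim\tau)^b\|\tau(\psi_\infty)\|$ is bounded by a constant times some $C^l$ norm of $\psi_\infty$. Summing (2) over the components therefore gives
$$\|\pi(\psi)\pi(g^{-1})\pi(\psi)\|\le C\delta^{-C}e^{-c_0|g|}.$$

Let $f_0$ be the density of $\Gamma qz_0$, where $z_0$ has law $\psi*\beta$. The projection $G\to\Omega$ has bounded multiplicity on a fixed compact set, so $f_0\le C\delta^{-C}$. The function $f-1$ is obtained from $f_0-1$ by applying $\pi(\psi)\pi(g^{-1})\pi(\psi)$ and then two averaging operators of norm at most one. This proves (b). ∎

The next proposition is where the assumption $\dim\mathfrak a\ge2$ enters.

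**Proposition 3.3 (random detour).** *There is an integer $k$ with the following property. For every $R\ge1$ and $\gamma\in\Gamma$ with $|\gamma|\le R$, there are $J\le k$, elements $s_1,\dots,s_J\in G$ of length at most $kR$, and random elements $h_1,\dots,h_J\in G$ such that:*

(i) *the distances $d_G(e,h_1)$, $d_G(h_js_j,h_{j+1})$ and $d_G(h_Js_J,\gamma)$ are at most $k$;*

(ii) *each $\Gamma h_j$ has a density of $L^2$ norm at most $k$.*

*Proof.* Write $\gamma=qa^vq'$ with $q,q'\in B$ and $v\in\Lambda^+$. Then $|a^v|\le3R$.

*A path in $\Lambda$.* Fix a nonzero $w_0\in\Lambda^+$ and put $w=TRw_0$. The integer $T$ will be chosen below, independently of $R$ and $\gamma$. Join $-w$ to $w$ by a half-circle centred at $0$ in $\mathfrak a$. Divide it into at most $CT$ arcs of length at most $R$, and round the division points to $\Lambda$. Adding three more points gives a sequence
$$v_0=0,\quad v_1=-w,\quad v_2,\ \dots,\ v_{J-2}=w,\quad v_{J-1}=v+w,\quad v_J=v,$$
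with $J\le CT$. Put $s_j=a^{v_j-v_{j-1}}$. Then $s_1=s_J=a^{-w}$. For $2\le j\le J-1$,
$$|s_j|\le n:=C_1R,\qquad |a^{v_{j-1}}|\ge C^{-1}TR-C,\tag{5}$$
where the integer $C_1\ge3$ and the constant $C$ do not depend on $T$.

*A random flat.* Fix a compact neighbourhood $O$ of $e$ inside $U^+P^-\cap U^-P^+$. Take independent random elements $b_1,b_2,z,z'$, with $b_1,b_2$ uniform on $O$ and $z,z'$ of law $\varphi_n$. Write
$$b_1=u^+p^-,\qquad b_2=u^-p^+,$$
where $u^\pm\in U^\pm$ and $p^\pm\in P^\pm$ lie in fixed compact sets. Put
$$y=u^+(a^vu^-a^{-v}),\qquad g=qzy.$$
Write $h\approx h'$ if $d_G(h,h')\le C$. By (1) and Lemma 3.2(a), $y\approx e$ and $g\approx e$. Moreover
$$ga^v=\gamma q''u^-,\qquad\text{where }q''=q'^{-1}(a^{-v}za^v)(a^{-v}u^+a^v)\approx e.$$
So $ga^v\approx\gamma$. Define
$$h_1=qzb_1,\qquad h_j=ga^{v_{j-1}}z'\quad(2\le j\le J-1),\qquad h_J=ga^vp^+a^w.$$

*Proof of (i).* It suffices to show that $h_j\approx ga^{v_{j-1}}$ and $h_js_j\approx ga^{v_j}$ for every $j$.

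- For $j=1$, the element $g^{-1}h_1=(a^vu^-a^{-v})^{-1}p^-$ lies in a bounded subset of $P^-$. So $a^w(g^{-1}h_1)a^{-w}$ is also bounded, by (1).
- For $2\le j\le J-1$, both $z'$ and $s_j^{-1}z's_j$ lie in $B$, by (5) and Lemma 3.2(a).
- For $j=J$, we have $h_J=ga^{v+w}(a^{-w}p^+a^w)$ and $h_Js_J=ga^vp^+$, and (1) applies.

*Proof of (ii).* We have $\Gamma h_1=\Gamma(qz)b_1$ and $\Gamma h_Js_J=\Gamma q''b_2$. The element $qz$ is bounded and independent of $b_1$. The element $q''$ is bounded and independent of $b_2$. So both points have uniformly bounded densities. Right translation preserves $\mu$, so the same holds for $\Gamma h_J$.

For $2\le j\le J-1$, write $h_j=qz(ya^{v_{j-1}})z'$ and condition on $b_1,b_2$. By (5) and Lemma 3.2(b), the conditional density of $\Gamma h_j$ has $L^2$ norm at most
$$1+C\exp(CR-C^{-1}TR).$$
Fix $T$ so large that this is at most $2$ for all $R\ge1$. Averaging over $b_1,b_2$ preserves the bound. ∎

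**Proof of Theorem B.** Let $k$ be as in Proposition 3.3. Choose $H$ with $\mu\{\operatorname{ht}>H\}<1/(2k^4)$. Apply Lemma 3.1 to
$$\Sigma=\{\sigma\in\Gamma:|\sigma|\le2H+2k\},$$
obtaining an exponent $k'$ and a constant $\varepsilon$. Decrease $\varepsilon$ so that $k\varepsilon<1/(2k^4)$.

Let $S$ be $(R,\varepsilon)$-typical, let $|\gamma|\le R$, and take $h_j,s_j$ from Proposition 3.3. By (4), the set
$$E_j=\{x:\operatorname{ht}(x)>H\ \text{ or }\ c(x,s_j)\notin S^k\}$$
has measure less than $k^{-4}$. By Cauchy–Schwarz, $\mathbb P(\Gamma h_j\in E_j)<1/k$. Since $J\le k$, there is an outcome with $\Gamma h_j\notin E_j$ for all $j$. For this outcome, write
$$\gamma=[h_1]\cdot c(\Gamma h_1,s_1)\cdot\big([h_1s_1]^{-1}[h_2]\big)\cdots c(\Gamma h_J,s_J)\cdot\big([h_Js_J]^{-1}\gamma\big).$$
The factors $c(\Gamma h_j,s_j)$ lie in $S^k$. Each other factor has the form $[h]^{-1}[h']$, where $d_G(h,h')\le k$ and one of $\Gamma h,\Gamma h'$ has height at most $H$. By (3), it lies in $\Sigma\subset S^{k'}$. Hence $\gamma\in S^m$ with $m=k^2+(k+1)k'$.

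For the last assertion, let $M=\sup_{|g|\le R}L(g)$. The set $\{\ell\le M/\varepsilon\}$ is $(R,\varepsilon)$-typical by Markov's inequality, and $\ell$ is subadditive. ∎

We also need the theorem of Lubotzky, Mozes and Raghunathan [LMR] that $\Gamma$ is undistorted in $G$. For admissible pairs it follows quickly from Theorem B.

**Corollary 3.4** ([LMR]). *The group $\Gamma$ is finitely generated, and $|\gamma|_\Gamma$ is comparable to $|\gamma|$.*

*Proof.* Put $D=4m/\varepsilon$ and $\theta=2\operatorname{ht}+2$. Choose $R_0$ with $\int_{\theta>R_0}\theta\,d\mu\le1/D$. Let $|\cdot|_\Gamma$ be the word length, a priori possibly infinite, for the finite set $\{\sigma\in\Gamma:|\sigma|\le R_0\}$. Clearly $|\gamma|\le R_0|\gamma|_\Gamma$. We prove $|\gamma|_\Gamma\le D|\gamma|$ by induction on $R=|\gamma|$. The case $R\le R_0$ is clear.

Let $R>R_0$ and $|g|\le R$. Write $g=b_1\cdots b_R$ with $b_j\in B$, and put $x_j=xb_1\cdots b_j$. Outside a set of measure at most $R\mu\{\theta\ge R\}\le1/D\le\varepsilon/2$, we have $\theta(x_j)<R$ for all $j<R$. For such $x$, (3) and the induction hypothesis give
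$$|c(x,g)|_\Gamma\le\sum_{j=0}^{R-1}\big(1+D\,\theta(x_j)\mathbf 1_{\theta(x_j)>R_0}\big).$$
The right side has integral at most $2R$. So $\{\sigma:|\sigma|_\Gamma\le4R/\varepsilon\}$ is $(R,\varepsilon)$-typical, and Theorem B gives $|\gamma|_\Gamma\le DR$. ∎

## 4. Proof of Theorem C

Constants may now depend on the action. By Corollary 3.4, $\ell(\gamma)\le C|\gamma|$. By (3) and the integrability of $\operatorname{ht}$, also $L(g)\le C|g|$. The cocycle identity shows that $L$ is symmetric and subadditive. Hence
$$N(v)=\lim_{n\to\infty}L(a^{nv})/n\qquad(v\in\Lambda)$$
exists and extends to a seminorm on $\mathfrak a$. It is $W$-invariant, because conjugation by a fixed element changes $L$ by a bounded amount.

**(a)** Put $f_g(x)=\ell(c(x,g))$. For $v\ne0$, the element $a^v$ acts ergodically on $\Omega$, by (2). Kingman's theorem gives
$$f_{a^{nv}}/n\to N(v)\quad\text{almost everywhere and in }L^1.\tag{6}$$
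Given $\eta>0$, choose finitely many nonzero $v\in\Lambda$ so that each $w\in\Lambda$ lies within $\eta\|w\|+C_\eta$ of a positive integer multiple of one of them. Since $\|f_{gg'}-f_g\|_1\le L(g')$, it follows from (6) that
$$\|f_{a^w}-N(w)\|_1\le C\eta\|w\|+o(\|w\|).$$
As $\eta$ is arbitrary, the left side is $o(\|w\|)$. Finally, if $g=qa^wq'$ with $q,q'\in B$, then
$$|f_g(x)-f_{a^w}(xq)|\le f_q(x)+f_{q'}(xqa^w),$$
and the right side has bounded integral. This proves (a). In particular
$$L(g)=N(\kappa(g))+o(|g|),\qquad L(a^w)=N(w)+o(\|w\|).\tag{7}$$

**(b)** If $N=0$, then $\sup_{|g|\le R}L(g)=o(R)$. The action is then sublinear by Theorem B. Conversely, suppose that for every $\eta>0$ we have $\ell(\gamma)\le\eta|\gamma|+C_\eta$. Then (3) gives $L(g)=o(|g|)$, so $N=0$.

**(c)** By (7), $d_N$ is a pseudometric. Add the identity sequence to the given countable set. For each pair $g,h$ in the set, define
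$$e_n^{g,h}(x)=\lambda_n^{-1}\big|d\big(c(x,g_n)o,\,c(x,h_n)o\big)-N(\kappa(g_n^{-1}h_n))\big|.$$
The distance in this formula equals $f_{g_n^{-1}h_n}(xg_n)$. So $e_n^{g,h}\to0$ in $L^1$, by (a) and the invariance of $\mu$.

Number the pairs by $p\in\mathbb N$. The functions $\sum_p2^{-p}\min(1,e_n^p)$ have integrals tending to zero. We can therefore choose $x_n\in\Omega$ with $e_n^p(x_n)\to0$ for every $p$. Then $g\mapsto(c(x_n,g_n)o)_n$ is the required map. It takes values in $X_\omega$ because the identity sequence maps to the base point. ∎

We record a consequence. The Weyl group of $G_i$ acts irreducibly on $\mathfrak a_i$, so $N|_{\mathfrak a_i}$ is either zero or a norm. Write $\lfloor v\rfloor$ for a point of $\Lambda$ nearest to $v$. By (7), the map $v\mapsto(a^{\lfloor\lambda_nv\rfloor})_n$ preserves distances from $(\mathfrak a,N)$ to $(\operatorname{Cone}(G),d_N)$. Apply (c) to the rational points and use the completeness of $X_\omega$. This gives:

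**Corollary 4.1.** *If the action is not sublinear, then $N|_{\mathfrak a_i}$ is a norm for some $i$. For every such $i$, the space $(\mathfrak a_i,N)$ embeds isometrically in $X_\omega$, and $d_N$ is bi-Lipschitz equivalent to $d_\omega$ on $\operatorname{Cone}(G_i)$.*

## 5. Higher rank cones do not embed in $L^1$

**Proposition 5.1.** *If $r_i\ge2$, the finite subsets of $(\operatorname{Cone}(G_i),d_\omega)$ do not embed in $L^1$ with uniformly bounded distortion.*

*Proof.* We work in $G_i$ and drop the index. For an indivisible relative root $\alpha$, let $U_\alpha$ be its root group, including the part belonging to $2\alpha$.

**Step 1: a cycle of flats.** Choose adjacent simple roots $\alpha',\alpha''$. The groups $U_{\alpha'}$ and $U_{\alpha''}$ do not commute. Indeed, $U_{-\alpha'}$ commutes with $U_{\alpha''}$, whereas $\langle U_{\alpha'},U_{-\alpha'}\rangle$ contains a representative of the reflection in $\alpha'$, which does not normalize $U_{\alpha''}$.

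Take a nontrivial commutator of elements of these two groups. It is a product of elements of the groups $U_\beta$, one for each indivisible root $\beta$ in the open cone spanned by $\alpha',\alpha''$ [Bo, 21.9]. Solve this relation for a nontrivial factor. We obtain a positive root $\beta$ and a sequence $u_0=e,u_1,\dots,u_J$ in $U^+$ such that
$$e\ne u_J\in U_\beta,\qquad u_{j-1}^{-1}u_j\in U_{\alpha_j}\quad(1\le j\le J),\tag{8}$$
where each $\alpha_j$ is a positive root not proportional to $\beta$.

**Step 2: an invariant metric.** Say that a pseudometric has *type $L^1$* if on each finite set it is a nonnegative combination of cut pseudometrics $|\mathbf 1_E(y)-\mathbf 1_E(y')|$. Equivalently, each finite set has a distance-preserving map to $L^1$. This is a convex condition, closed under pointwise limits.

Suppose that all finite subsets embed with distortion at most $D$. Let $\mathcal P<\operatorname{Cone}(G)$ consist of the sequences in the solvable group $a^\Lambda U^+$. Consider the pseudometrics $\rho$ of type $L^1$ on $\mathcal P$ with $d_\omega\le\rho\le Dd_\omega$. By Tychonoff's theorem they form a nonempty compact convex set. The group $\mathcal P$ acts on this set by left translation. It is solvable, hence amenable as a discrete group, so some such $\rho$ is left-invariant.

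For $u\in U^+$ and $v\in\mathfrak a_{\mathbb Q}=\Lambda\otimes\mathbb Q$, put $y(u,v)=(ua^{\lfloor\lambda_nv\rfloor})_n\in\mathcal P$. On $Y=\{0,\dots,J\}\times\mathfrak a_{\mathbb Q}$ define
$$\rho'\big((j,v),(j',v')\big)=\lim_{k\to\omega}\frac1k\,\rho\big(y(u_j,kv),\,y(u_{j'},kv')\big).$$
This is a finite pseudometric of type $L^1$, with three properties.

- **(P1)** $\rho'((j,v),(j,v'))=M(v'-v)$ for a function $M$ satisfying $M(tv)=|t|M(v)$ for $t\in\mathbb Q$.
- **(P2)** If $u_j^{-1}u_{j'}\in U_\alpha$ and $\alpha(v)\ge0$, then $\rho'((j,v),(j',v))=0$.
- **(P3)** If $\beta(v)<0$, then $\rho'((0,v),(J,v))>0$.

For (P1), rounding errors have $d_\omega$-length zero. By left invariance, $\rho(y(u,v),y(u,v'))$ is therefore a symmetric subadditive function of $v'-v$, and $M$ is its homogenization.

For (P2) and (P3), use a faithful representation with a basis of weight vectors. If $z\in U_\alpha$, every nonzero matrix entry of $z-1$ raises weights by a positive multiple $l\alpha$. Passing to $a^{-w}za^w$ multiplies that entry by $t^{-l\alpha(w)}$. Hence $a^{-w}za^w$ is bounded when $\alpha(w)$ is bounded below. If $z\ne e$, its word length is at least $-C^{-1}\alpha(w)-C$. Both properties now follow from $d_\omega\le\rho\le Dd_\omega$.

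**Step 3: the cuts are half-spaces.** There is a measure $\nu$ on $2^Y\setminus\{\varnothing,Y\}$ such that
$$\rho'(y,y')=\nu\{E:E\text{ separates }y\text{ from }y'\}.$$
To obtain it, take cut representations on an exhaustion of $Y$ by finite sets, and pass to a vague subsequential limit. This works because the sets of cuts separating a given pair are compact and open, cover the space, and have eventually constant measure.

For a cut $E$, put $E_j=\{v:(j,v)\in E\}$. By (P1), the triangle inequality is an equality for ordered collinear triples in $\{j\}\times\mathfrak a_{\mathbb Q}$. There are countably many such triples. So for almost every $E$, both $E_j$ and its complement are closed under rational convex combinations.

Call $E_j$ *nontrivial* if both sets are nonempty. In that case their real convex hulls are disjoint, since a feasible rational system of linear inequalities has a rational solution. Hence there is a unique oriented affine hyperplane $H_j$ such that $E_j$ contains all rational points strictly on its positive side and none strictly on its negative side.

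**Step 4: following a hyperplane around the cycle.** Suppose $u_j^{-1}u_{j'}\in U_\alpha$. By (P2), for almost every $E$ the sets $E_j$ and $E_{j'}$ agree on $\{\alpha\ge0\}$. If $E_j$ is nontrivial and $H_j$ is not parallel to $\ker\alpha$, then $H_j$ meets $\{\alpha>0\}$. It follows that $E_{j'}$ is nontrivial and that $H_{j'}=H_j$, with the same orientation.

Suppose one of $E_0,E_J$ is nontrivial, with hyperplane $H$. If $H$ is not parallel to $\ker\beta$, apply this observation to the pair $0,J$. If $H$ is parallel to $\ker\beta$, it is parallel to none of the $\ker\alpha_j$, and we apply the observation along the sequence (8). In both cases $H_0=H_J$ as oriented hyperplanes. If instead $E_0$ and $E_J$ are both trivial, they are equal by (P2).

So almost every cut separating $(0,v)$ from $(J,v)$ has $E_0$ nontrivial and $v\in H_0$. Fix a basis $(e_l)$ of $\Lambda$ and a rational $\eta>0$. Such a cut separates $(0,v-\eta e_l)$ from $(0,v+\eta e_l)$ for some $l$. Therefore
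$$\rho'\big((0,v),(J,v)\big)\le2\eta\sum_lM(e_l).$$
Letting $\eta\to0$ contradicts (P3). ∎

## 6. Proofs of Theorem A and Corollary D

**Proof of Theorem A.** We first reduce to admissible pairs, using standard facts from [M, I.2.3, II.6, II.7]. The lattice $\Gamma$ has property (T), so it is finitely generated and has finite abelianization. The map $\widetilde G\to G$ from the simply connected cover is proper, with finite kernel, normal image and abelian cokernel. So the preimage of $\Gamma$ is a lattice in $\widetilde G$ that maps onto a finite index subgroup of $\Gamma$.

This preimage is virtually a product of irreducible lattices in subproducts of $\widetilde G$. Each of these is admissible: every simple factor acts ergodically by irreducibility, and has property (T). Sublinearity passes from the factors to their product, through finite kernels, and to finite index overgroups. Hence one of these admissible lattices acts non-sublinearly.

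For that lattice, Corollary 4.1 gives conclusion (1). Conclusion (2) follows from Corollary 4.1, Theorem C(c) and Proposition 5.1. ∎

**Remark.** Conclusion (2) also holds for quasi-actions, such as uniformly Lipschitz actions. Apply Theorem A to $\Gamma$ with the left-invariant pseudometric $\sup_{\sigma\in\Gamma}d((\sigma\gamma)\cdot o,(\sigma\gamma')\cdot o)$, which is quasi-isometric to the orbit.

**Proof of Corollary D.** We use three known facts.

- An ultralimit of CAT(0) spaces of geometric dimension at most $n$ has geometric dimension at most $n$ [Ly, Lemma 11.1].
- Geometric dimension equals the supremum of the topological dimensions of compact subsets [Kl].
- Let a finitely generated group act on a complete finite-dimensional CAT(0) space. If simple random walk has zero drift in the space, the group fixes a point at infinity or preserves a flat [I, Theorem A].

Suppose the corollary fails. Choose a fixed-point-free action on a complete CAT(0) space $X$ of least dimension $n<r$. Let $\Delta(x)$ be the maximal displacement of $x$ under a fixed finite generating set.

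For each $j\geq 1$ there is $x_j$ such that $\Delta\ge\Delta(x_j)/2$ on the ball of radius $j\Delta(x_j)$ about $x_j$. Otherwise, repeatedly halving $\Delta$ would produce a Cauchy sequence converging to a fixed point. Thus $\Gamma$ acts on $Y=\lim_\omega(X,d/\Delta(x_j),x_j)$ with $\Delta\ge1/2$ everywhere, and $\dim Y\le n$.

The cones of $Y$ have dimension less than $r$. By Theorem A the action on $Y$ is sublinear, so it has zero drift. An invariant flat would contain a fixed point, by property (T). Hence $\Gamma$ fixes the endpoint of a geodesic ray $\zeta$.

The group then acts on $Y'=\lim_\omega(Y,\zeta(j))$, still with $\Delta\ge1/2$. The ray defines an oriented line in $Y'$ that is parallel to all its translates. Its parallel set is invariant and splits as $Z\times\mathbb R$, where $Z$ is complete CAT(0) of dimension less than $n$. The group acts on $\mathbb R$ by translations, hence trivially. It fixes a point of $Z$ by minimality of $n$. This contradicts $\Delta\ge1/2$. ∎

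## 7. Proof of Theorem E

A sublinear action has no loxodromic element, so it is elliptic or parabolic by Gromov's classification. Suppose the action is not sublinear, and replace $X$ by the orbit $\Gamma o$.

The cones of $X$ are $0$-hyperbolic and contain no normed plane. By Corollary 4.1, after renumbering, $r_1=1$ and $N|_{\mathfrak a_1}\ne0$. Fix a nonzero dominant $v\in\Lambda_1$, and put
$$a=a^v,\qquad \tau=N(v)>0,\qquad G'=\prod_{i>1}G_i,\qquad Q=P_1^+\times G'.$$
By admissibility, $G'$ is nontrivial and acts ergodically on $\Omega$. So the projection of $\Gamma$ to $G_1$ is dense.

**A boundary map.** Put $y_n(h)=[ha^n]o$. By Birkhoff's theorem and (6), almost every $h\in G$ satisfies
$$\operatorname{ht}(\Gamma ha^n)=o(n),\qquad d(o,y_n(h))=\tau n+o(n).\tag{9}$$
For such $h$, (1) and (3) give $d(y_n(h),y_n(hq))=o(n)$ for each $q\in Q$. So the set where (9) holds is left $\Gamma$-invariant and right $Q$-invariant.

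Taking $q=a$ shows that the Gromov products satisfy $(y_n(h)\mid y_{n+1}(h))_o=\tau n+o(n)$. For small $\eta>0$, the function $e^{-\eta(\cdot\mid\cdot)_o}$ satisfies the triangle inequality along chains, up to a fixed factor. Summing a geometric series shows that $y_n(h)$ converges to a point $\phi(h)\in\partial X$, with
$$(y_n(h)\mid\phi(h))_o\ge\tau n-o(n).\tag{10}$$
Also $\phi(hq)=\phi(h)$ for $q\in Q$. We obtain a measurable $\Gamma$-equivariant map $\phi$, defined almost everywhere on $G/Q=G_1/P_1^+$.

Let $w\in G_1$ represent the nontrivial Weyl element. Then
$$d(y_n(h),y_n(hw))=\ell\big(c(\Gamma ha^n,a^{-2n}w)\big).$$
By (6), this quantity divided by $n$ tends to $2\tau$ in $L^1(\Omega)$. Along a subsequence, therefore, $(y_n(h)\mid y_n(hw))_o=o(n)$ for almost every $h$. By (10), $\phi(h)\ne\phi(hw)$ almost everywhere. The pairs $(hQ,hwQ)$ form the conull $G$-orbit in $(G/Q)^2$, so $\phi$ separates almost every pair of points.

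**The upper bound.** Let $\nu$ be the $K_1$-invariant probability measure on $G/Q$. Let $E_t\subset(G/Q)^3$ consist of the triples whose images under $\phi$ have pairwise Gromov products at $o$ at most $t$. Then $\nu^3(E_t)\to1$ as $t\to\infty$.

Elements of $B_1^3$ have uniformly bounded Radon–Nikodym derivatives on $(G/Q,\nu)$. So for one sufficiently large $t$, we have $E_t\cap\gamma E_t\ne\varnothing$ whenever $|\gamma_1|\le3$. For such $\gamma$, both $o$ and $\gamma o$ lie within $t+C$ of a centre of the same ideal triangle. Hence $\ell$ is bounded on $\{\gamma:|\gamma_1|\le3\}$.

For general $\gamma$, approximate a shortest $B_1$-path from $e$ to $\gamma_1$ by projections of lattice elements. Subadditivity gives
$$\ell(\gamma)\le C|\gamma_1|+C.\tag{11}$$

**The lower bound.** Regard $g=\gamma_1$ as an element of $G$, and write $c(x,g)=fgf'^{-1}$ as in §2. By density, choose $\sigma,\sigma'\in\Gamma$ with first components within distance $1$ of $f_1,f'_1$, and so close to them that the first components of $\sigma\gamma\sigma'^{-1}$ and $c(x,g)$ are within distance $1$. Then (11) gives
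$$\ell(c(x,g))\le\ell(\gamma)+C\big(\operatorname{ht}(x)+\operatorname{ht}(xg)+1\big).$$
Integrating gives $L(\gamma_1)\le\ell(\gamma)+C$. By (7), $L(\gamma_1)\ge C^{-1}|\gamma_1|-C$. ∎
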